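\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Hone}{\mathcal{H}^1}
\newcommand{\Loops}{\mathcal{L}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\sw}{\mathsf{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{Dynamic scaling for the Allen--Cahn equation\\ and mean-curvature flow in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

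\begin{abstract}
We prove the dynamic scaling hypothesis for two-phase coarsening by curvature in the plane, for the initial state in which the cells of a hexagonal tiling choose their phases independently and with equal probabilities. After parabolic rescaling the evolution converges in law to a statistically self-similar, isotropic mean-curvature flow, which we construct from the self-touching fractal loops of $\mathrm{CLE}_6$. No interface is lost in the limit, and the length per unit area obeys the Allen--Cahn law $e(t)\sim c_*t^{-1/2}$. For cells that are large compared with the interface width, the Allen--Cahn equation has the same scaling limit. This holds for all times if the transition profile has finite width, and for exponentially long times if the wells are nondegenerate.

\medskip
\noindent\textbf{Keywords:} Mean curvature flow, Allen--Cahn equation, coarsening, critical percolation

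\medskip
\noindent\textbf{Mathematical Subject Classification:} 53E10, 35K57, 60K35, 82C26
\end{abstract}

\section*{Introduction}

An alloy that is cooled quickly from a disordered state breaks up into a fine mixture of ordered domains, and this mixture then coarsens. Allen and Cahn \cite{AC} described the process by the equation
\begin{equation}\label{AC}
\partial_t u=\Delta u-\frac1{\eps^2}W'(u)
\end{equation}
with a double-well potential $W$, and observed that its transition layers move by mean curvature. Two predictions have guided the subject \cite{Lifshitz,AC,OJK,Mullins,Bray}. The first is the \emph{Allen--Cahn law}: the amount of interface per unit volume decays like $t^{-1/2}$. The second is the \emph{dynamic scaling hypothesis}: seen on the length scale $\sqrt t$, the pattern converges in distribution. In particular its two-point correlation becomes a function of $|x|/\sqrt t$ alone.

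\medskip

The passage from \eqref{AC} to mean-curvature flow is well understood when the initial interface stays fixed as $\eps\downarrow0$. For two phases it was justified for smooth flows by de Mottoni and Schatzman \cite{dMS} and Chen \cite{Chen}, and past singularities by Evans, Soner and Souganidis \cite{ESS} and Ilmanen \cite{Ilmanen}. For several phases, Laux and Simon \cite{LS} proved convergence to a distributional solution in the sense of Luckhaus and Sturzenhecker \cite{LuSt}, assuming that no energy is lost in the limit. For suitable potentials, unconditional results were later obtained by Fischer and Marveggio \cite{FM} up to the first singularity, and by Laux and Takasao \cite{LT} globally in time in the sense of Brakke.

The long-time behavior after a quench is also a sharp-interface limit, since $u(\lambda x,\lambda^2t)$ solves \eqref{AC} with $\eps/\lambda$ in place of $\eps$. But it lies outside these theories. The rescaled initial data have energy of order $\lambda$ per unit volume, and they converge weakly to a constant. Both a bound on the energy and the initial condition of the limit have to come from elsewhere.

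\medskip

Rigorous results on coarsening are much scarcer. The method of Kohn and Otto \cite{KO} gives one-sided, time-averaged bounds for models that conserve the order parameter. Self-similarity has been established for reduced models in one dimension, starting with Carr and Pego \cite{CP}. Hairer, L\^e and Rosati \cite{HLR} showed that \eqref{AC} with small, rapidly mixing random data first forms interfaces along the nodal set of a Gaussian field, which then moves by mean curvature. Their result covers a bounded range of the coarsening time. No law can hold for all initial data, since parallel lines never coarsen and an array of discs disappears in finite time. To our knowledge, neither prediction has been proved for mean-curvature flow from any disordered initial state.

\medskip

The closest earlier work is in the physics literature. Arenzon, Bray, Cugliandolo and Sicilia \cite{ABCS} observed that a symmetric quench in the plane should be governed by critical percolation. Since every closed interface loses area at the same rate, they obtained the distribution of the enclosed areas and found it to be of scaling form. We take the link with percolation from them. Their argument does not determine the shapes of the curves, and so gives neither lengths nor correlations. On the analytic side, Lauer \cite{Lauer} proved that a Jordan curve of measure zero becomes smooth instantly under curve shortening flow, by bounding its length in terms of the number of times it crosses thin strips. We use his idea of counting crossings. His theorem does not apply here, because the scaling limits of percolation interfaces \cite{Smirnov,CN} touch themselves.

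\medskip

Our main results, Theorems \ref{thm limit} and \ref{thm law}, prove both predictions for planar mean-curvature flow starting from independent fair signs on a hexagonal tiling. The convergence of the energies is part of the conclusion. Theorem \ref{thm AC} transfers the scaling limit to \eqref{AC}. For potentials such as $(1-u^2)^m$ with $1<m<2$ it gives dynamic scaling as $t\to\infty$ for one fixed equation and one fixed initial ensemble. For the quartic potential we reach times that are exponentially large in the cell size. For the diffuse energy we prove only the lower half of the Allen--Cahn law, with the constant of the sharp-interface problem. We do not treat more than two phases or higher dimensions.

The proof rests on two deterministic estimates. The first bounds the length of a curve at time $t$ by its initial crossing numbers at scales up to $\sqrt t$. It is linear in these numbers, so it can be summed over an infinite random family of curves. The second is the core of the paper. We measure the distance between two curves by the least area swept out by an isotopy between them. The flow does not increase this distance, and uniformly close curves are close in this distance if they are, uniformly, of dimension less than two. This defines the flow of a self-touching fractal loop and shows that it depends continuously on the loop.

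\medskip

Section \ref{sec results} contains the setting and the statements. In Section \ref{sec comp} we prove the length estimate and deduce compactness and the energy bounds. In Section \ref{sec conv} we explain the idea of the convergence proof, treat a single interface, and then pass to the limit in the whole partition. Section \ref{sec diffuse} deals with the Allen--Cahn equation.

\section{Main results}\label{sec results}

In the plane, mean-curvature flow is curve shortening flow. By Gage and Hamilton \cite{GH} and Grayson \cite{Grayson}, a smooth Jordan curve $\gamma$ evolves through smooth Jordan curves $\gamma_t$ until it shrinks to a round point. We write $D_\gamma(t)$ for the domain enclosed by $\gamma_t$, and let both be empty from the extinction time on. With $\ell$ denoting length and $k$ curvature,
\begin{equation}\label{area length}
|D_\gamma(t)|=\big(|D_\gamma(0)|-2\pi t\big)_+,\qquad \frac{d}{dt}\ell(\gamma_t)=-\int_{\gamma_t}k^2\,ds .
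\end{equation}
The distance between disjoint curves does not decrease. By comparison with circles, the sign
\[
s_\gamma(x,t):=1-2\cdot\one_{D_\gamma(t)}(x)
\]
equals $s_\gamma(x,0)$ as long as $\sqrt{2t}<\dist(x,\gamma)$.

\begin{defn}[Random quench]\label{def quench}
Tile $\R^2$ by regular hexagons of side $\delta$, and translate the tiling by a vector uniformly distributed in one hexagon. Give the hexagons independent signs $\pm1$, each with probability $\frac12$. Almost surely, the edges between opposite signs form a locally finite family of disjoint simple closed polygons. Replace the two half-edges at each corner by the circular arc tangent to them at the midpoints of the edges, and smooth slightly at these midpoints by a fixed rule. Let $\Loops^\delta$ be the resulting family of smooth Jordan curves. Let $\chi^\delta_0$ be the function with values $\pm1$ that jumps across these curves and has the given sign at the center of each hexagon. Its evolution by mean curvature is
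\begin{equation}\label{def chi}
\chi^\delta(x,t):=\chi_0^\delta(x)\prod_{\gamma\in\Loops^\delta}s_\gamma(x,t)\,s_\gamma(x,0),
\qquad\text{with interface}\quad \Gamma^\delta_t:=\bigcup_{\gamma\in\Loops^\delta}\gamma_t .
\end{equation}
\end{defn}

Locally only finitely many factors in \eqref{def chi} differ from $1$. Each circular arc has radius $\sqrt3\delta/2$, and its normal segments of length $3\delta/5$ stay in one triangle of the dual lattice. So, for a slight enough smoothing, the curves have disjoint embedded closed tubular neighborhoods of radius $\delta/2$. At distance at least $\delta/4$ from the curves, $\chi_0^\delta$ agrees with the signs of the hexagons.

The law of $\chi^\delta$ is invariant under translations and under a change of sign, and
\begin{equation}\label{scaling}
\chi^\delta(\lambda x,\lambda^2t)\quad\text{has the law of}\quad\chi^{\delta/\lambda}(x,t).
\end{equation}
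Hence the limit of large times is the limit $\delta\downarrow0$. In this limit $\Loops^\delta$ converges in law to a family $\Loops$ of fractal loops, the nested conformal loop ensemble $\mathrm{CLE}_6$ in the plane; see (P3) below.

\begin{thm}[Scaling limit]\label{thm limit}
As $\delta\downarrow0$, the fields $\chi^\delta$ converge in law in $C\big((0,\infty);L^1_{\rm loc}(\R^2)\big)$ to a random field $\chi_*$ with values $\pm1$. It has the following properties.
\begin{enumerate}[(i)]
\item Its law is invariant under Euclidean motions, under a change of sign, and under the rescalings $(x,t)\mapsto(\lambda x,\lambda^2t)$. Up to a global sign, $\chi_*$ is a measurable function of $\Loops$.
\item Almost surely, its interface $\Gamma^*_t$ consists for all $t>0$ of disjoint smooth Jordan curves moving by curvature. Each compact subset of $\R^2\times(0,\infty)$ meets only finitely many of these moving curves.
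\item For each $t>0$, the length measure of $\Gamma_t^\delta$ converges in law in the vague topology, jointly with $\chi^\delta$, to the length measure of $\Gamma^*_t$.
\end{enumerate}
\end{thm}

By (ii) and \eqref{area length}, $\chi_*$ is a distributional solution in the sense of \cite{LuSt,LS} on compact subsets of $\R^2\times(0,\infty)$. Part (iii) is the sharp-interface form of the energy convergence assumed in those papers. We define the energy density and the limiting correlation function by
\[
e^\delta(t):=\E\,\Hone\big(\Gamma^\delta_t\cap[0,1)^2\big),\qquad
f(|x|):=\E\big[\chi_*(0,1)\chi_*(x,1)\big].
\]

\begin{thm}[Allen--Cahn law and dynamic scaling]\label{thm law}
The constant $c_*:=\E\,\Hone(\Gamma^*_1\cap[0,1)^2)$ is positive and finite. For every fixed $\delta>0$ the following hold.
\begin{enumerate}[(i)]
\item $\lim_{t\to\infty}\sqrt t\,e^\delta(t)=c_*$.
\item For all points $(x_1,t_1),\dots,(x_n,t_n)\in\R^2\times(0,\infty)$,
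\[
\lim_{\lambda\to\infty}\E\prod_{i=1}^n\chi^\delta(\lambda x_i,\lambda^2t_i)=\E\prod_{i=1}^n\chi_*(x_i,t_i).
\]
\item $\lim_{t\to\infty}\sup_{x}\big|\E[\chi^\delta(0,t)\chi^\delta(x,t)]-f(|x|/\sqrt t)\big|=0$.
\end{enumerate}
Moreover $|f(r)|\le Cr^{-\alpha}$ for some $\alpha>0$, and Porod's law holds: $f(r)=1-\frac4\pi c_*r+o(r)$ as $r\downarrow0$.
\end{thm}

We turn to \eqref{AC}. Let $W\in C^{1,\beta}([-1,1])$ for some $\beta>0$, with $W(\pm1)=W'(\pm1)=0$. In $(-1,1)$ let $W$ be positive and of class $C^2$, with $W''$ bounded from below. Then initial data with values in $[-1,1]$ have a unique solution with values in $[-1,1]$. It is classical for $t>0$, and the comparison principle holds. We call the wells
\begin{enumerate}
\item \emph{sharp} if $\int_{-1}^1W^{-1/2}\,du<\infty$, as for $W=(1-u^2)^m$ with $1<m<2$;
\item \emph{nondegenerate} if $W\in C^2([-1,1])$ and $W''(\pm1)>0$, as for $W=(1-u^2)^2$.
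\end{enumerate}
Let $u^\delta_\eps$ solve \eqref{AC} on $\R^2$, with initial value on each hexagon equal to its sign.

\begin{thm}[Allen--Cahn equation]\label{thm AC}
Let the wells be sharp or nondegenerate. There are positive constants $\kappa,c,C,\alpha$, depending only on $W$, such that for $\delta\ge\kappa\eps$ and all $x\in\R^2$
\begin{equation}\label{AC estimate}
\E\big|u^\delta_\eps(x,t)-\chi^\delta(x,t)\big|\le C\Big(\frac{\delta}{\sqrt t}\Big)^\alpha .
\end{equation}
This holds for all $t\ge\delta^2$ if the wells are sharp, and for $\delta^2\le t\le\eps^2e^{c\delta/\eps}$ if they are nondegenerate. It has the following consequences.
\begin{enumerate}[(i)]
\item Let $\delta\downarrow0$, with $\delta\ge\kappa\eps$ for sharp wells, and with $\eps\downarrow0$ and $\delta\ge\kappa\eps|\log\eps|$ for nondegenerate wells. Then $u_\eps^\delta\to\chi_*$ in law in $L^1_{\rm loc}(\R^2\times(0,\infty))$.
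\item Let the wells be sharp, and fix $\eps$ and $\delta\ge\kappa\eps$. Then parts (ii) and (iii) of Theorem \ref{thm law} hold with $u=u_\eps^\delta$ in place of $\chi^\delta$. With $\sigma:=\int_{-1}^1\sqrt{2W}\,du$,
\begin{equation}\label{AC lower}
\liminf_{t\to\infty}\sqrt t\;\E\Big[\frac\eps2|\nabla u|^2+\frac1\eps W(u)\Big](0,t)\ge\sigma c_* .
\end{equation}
\end{enumerate}
\end{thm}

\begin{rem}
For nondegenerate wells, two parallel fronts at distance $\delta$ merge after a time exponential in $\delta/\eps$, and this changes the connectivity of the phases. We do not know whether the scaling limit survives these rare events. We also leave open whether equality holds in \eqref{AC lower}.
\end{rem}

We write $A\lesssim B$ if $A\le CB$ with a universal constant $C$. Balls without a specified center are centered at the origin. A \emph{dyadic} number is one of the form $2^{-j}$ with $j\ge0$. The \emph{uniform distance} of two continuous closed curves is $\inf_\phi\sup|\gamma-\tilde\gamma\circ\phi|$, the infimum being taken over the homeomorphisms of the circle.

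\section{Compactness}\label{sec comp}

\subsection{Results}

The length of a percolation interface of diameter one diverges as $\delta\downarrow0$, so we need another measure of its size. For a closed curve $\gamma$ and $r>0$, let $N_r(\gamma)$ be the largest number of non-overlapping arcs of $\gamma$ of diameter at least $r$. Here non-overlapping refers to the parameter intervals. These numbers are essentially monotone along the flow, as in \cite{Lauer}.

\begin{lem}\label{lem crossing}
For every smooth Jordan curve, $N_{4r}(\gamma_t)\le2N_r(\gamma)$ for all $r,t>0$.
\end{lem}

The next estimate says that the flow forgets the structure of the curve below the scale $\sqrt t$.

\begin{prop}\label{prop length}
For every smooth Jordan curve and every $t>0$,
\begin{equation}\label{length estimate}
\ell(\gamma_t)\lesssim\sqrt t\,\sum_{j\ge0}8^{-j}N_{2^{-j}\sqrt t}(\gamma).
\end{equation}
\end{prop}

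Fix an exponent $p\in(1,2)$, to be specified below. For $M\ge1$ let
\[
\J_M:=\big\{\gamma\text{ a smooth Jordan curve}:\ N_\rho(\gamma)\le M\rho^{-p}\text{ for all dyadic }\rho\big\}.
\]

\begin{lem}\label{lem compact}
Let $\gamma^n\in\J_M$ lie in a fixed ball, and let $|D_{\gamma^n}(0)|\to A>0$. Then a subsequence of the flows converges smoothly and with multiplicity one, locally uniformly for $t\in(0,A/2\pi)$, to a curve shortening flow of Jordan curves.
\end{lem}

We now state what we use from percolation theory. Let $K(x;r,R)$ be the largest number of non-overlapping arcs of curves in $\Loops^\delta$ that join $\partial B_r(x)$ to $\partial B_R(x)$.

\begin{enumerate}
\item[(P1)] There is $\alpha\in(0,\frac12]$ such that, for all $\delta$, $x$ and $r<R$,
\[
\E\,K(x;r,\tfrac32r)^2\lesssim1,\qquad\Prob\big(K(x;r,R)\ge1\big)\lesssim(r/R)^{2\alpha}.
\]
For $\delta\le1$, the probability that some curve of $\Loops^\delta$ lies in $B_{50}$ and surrounds $B_2$ is bounded from below.
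\item[(P2)] $\limsup_{\delta\downarrow0}\Prob\big(K(x;r,R)\ge4\big)\lesssim(r/R)^{9/8}$.
\item[(P3)] As $\delta\downarrow0$, the family $\Loops^\delta$ converges in law to a random closed set $\Loops$ of closed curves. The topology is that of the Hausdorff distance induced by the uniform distance on the sphere $\R^2\cup\{\infty\}$. The law of $\Loops$ is invariant under Euclidean motions.
\end{enumerate}

For $r\ge100\delta$, (P1) is the standard consequence of the Russo--Seymour--Welsh and van den Berg--Kesten inequalities; see \cite{AB,Nolin}. For smaller $r$ it follows as well. Indeed, the curves then have length $\lesssim r$ in $B_{2r}(x)$, and because of the random translation they meet $B_r(x)$ with probability $\lesssim r/\delta$. Statement (P2) holds because four crossing interfaces produce four arms of alternating signs, and the four-arm exponent is $5/4$ by Smirnov and Werner \cite{SW}; see also \cite{Nolin}. Statement (P3) is the theorem of Camia and Newman \cite{CN,CN2}, which builds on \cite{Smirnov}. Our rounding and translation move each curve by $O(\delta)$ and do not affect it. From now on $p:=2-\alpha/2$.

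For dyadic $\rho$, let $\Q_\rho$ be the set of half-open squares of the grid $\frac\rho4\Z^2$. For $Q\in\Q_\rho$ let $K_Q(\gamma)$ be the largest number of non-overlapping arcs of $\gamma$, oriented counterclockwise, that start in $Q$ and have diameter at least $\rho$. Then
\begin{equation}\label{N by K}
N_\rho(\gamma)\le\sum_{Q\in\Q_\rho}K_Q(\gamma).
\end{equation}
For $\eta\ge0$, let $Y_Q(\eta)$ be the sum of $K_Q(\gamma)$ over all $\gamma\in\Loops^\delta$ with $\diam\gamma\ge\eta$.

\begin{lem}\label{lem counts}
For all $\delta$, all $Q\in\Q_\rho$ and all $\eta>0$, we have $\E\,Y_Q(0)^2\lesssim1$ and $\E\,Y_Q(\eta)\lesssim(\rho/\eta)^\alpha$.
\end{lem}

Together with Proposition \ref{prop length} this gives the a priori estimate for the random flow. By \eqref{scaling} it already implies $e^\delta(t)\asymp t^{-1/2}$ for all $t\ge\delta^2$.

\begin{prop}\label{prop energy}
For $\delta\le1$ we have $1\lesssim e^\delta(1)\lesssim1$. The random variables $\Hone(\Gamma^\delta_1\cap[0,1)^2)$, $\delta\le1$, are uniformly integrable.
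\end{prop}

\subsection{Proofs}

\begin{proof}[Proof of Lemma \ref{lem crossing}]
We use the classical lap number argument \cite{Matano}. For $i\in\{1,2\}$ and $m\in\Z$, let $U_{i,m}(t)$ be the largest number of non-overlapping arcs of $\gamma_t$ with one endpoint in $\{x_i<mr\}$ and the other in $\{x_i>(m+1)r\}$. If it is not zero, it is the largest length of a cyclic sequence of points on $\gamma_t$ that lie alternately in these two half-planes.

The coordinate $x_i$ solves the heat equation on the moving curve. By the maximum principle, each of these points is joined to time zero by a path in $S^1\times[0,t]$ along which the curve stays in the same half-plane. Paths of opposite type do not meet. Two paths of the same type do not meet either, since they would cut off a point of the opposite type from time zero. The cyclic order is therefore preserved, and $U_{i,m}(t)\le U_{i,m}(0)$.

On an arc of diameter at least $4r$, one coordinate oscillates by more than $2r$. Hence $N_{4r}(\gamma_t)\le\sum_{i,m}U_{i,m}(t)$. Each arc counted by $U_{i,m}(0)$ contains a subarc that joins the two sides of the strip $\{mr<x_i<(m+1)r\}$ within the strip. For fixed $i$ these subarcs do not overlap, so $\sum_mU_{i,m}(0)\le N_r(\gamma)$.
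\end{proof}

\begin{proof}[Proof of Proposition \ref{prop length}]
\textit{Step 1: An interpolation inequality.}
Every smooth closed curve satisfies
\begin{equation}\label{interpolation}
\ell\le4rN_r+8r^2\int k^2\,ds\qquad\text{for all }r>0.
\end{equation}
If $\ell<2r$, this follows from $\int k^2\,ds\ge4\pi^2/\ell$. Otherwise the curve contains at least $\ell/4r$ non-overlapping arcs of length $2r$. An arc with $\int|k|\,ds\le1$ has diameter at least $2r\cos\frac12\ge r$, so there are at most $N_r$ of those. Each of the others has $\int k^2\,ds\ge1/2r$. Thus $\ell/4r\le N_r+2r\int k^2\,ds$.

\textit{Step 2: Iteration over scales.}
We may assume that $t$ is smaller than the extinction time. Apply \eqref{interpolation} to $\gamma_\tau$, with $4r$ in place of $r$. By Lemma \ref{lem crossing} and \eqref{area length},
\[
\ell(\gamma_\tau)\le32rN_r(\gamma)-128r^2\frac{d}{d\tau}\ell(\gamma_\tau).
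\]
Put $t_j=2^{-j}t$ and $r_j=2^{-j}\sqrt t$. Integrating over $[t_{j+1},t_j]$ with $r=r_j$ gives
\[
\ell(\gamma_{t_j})\le32r_jN_{r_j}(\gamma)+e^{-2^j/256}\,\ell(\gamma_{t_{j+1}}).
\]
Since $\ell(\gamma_{t_j})\le\ell(\gamma)<\infty$, iteration yields $\ell(\gamma_t)\le32\sum_je^{-(2^j-1)/256}r_jN_{r_j}(\gamma)$, which implies \eqref{length estimate}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem compact}]
Fix $0<t_1<A/8\pi$. By Proposition \ref{prop length}, the lengths of $\gamma^n_{t_1}$ are bounded. By \eqref{area length}, there are times in $(t_1,2t_1)$ at which $I:=\int k^2\,ds$ is bounded uniformly in $n$. From $\|k\|_\infty^2\le I/\ell+2I^{1/2}\|k_s\|_2$ and $1/\ell\le I/4\pi^2$ we obtain
\[
\frac{dI}{dt}=-2\int k_s^2\,ds+\int k^4\,ds\lesssim I^3 .
\]
So $I$ stays bounded for a time independent of $n$, and parabolic smoothing then bounds all derivatives of $k$. The lengths are bounded below by the isoperimetric inequality. Hence a subsequence converges smoothly, on some time interval contained in $(t_1,3t_1)$, to an immersed curve shortening flow.

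Suppose that two sheets of the limit meet. As limits of disjoint sheets, they are tangent there and locally ordered. By the strong maximum principle they coincide near that point. Therefore the limit curve is a covering of an embedded curve. The covering has degree one, because a Jordan curve in an annulus winds around it at most once.

Thus the limit is embedded. By Grayson's theorem it stays smooth until time $A/2\pi$, and by continuous dependence on the data the smooth convergence persists until then. We conclude by letting $t_1\downarrow0$ and taking a diagonal subsequence.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem counts}]
Let $x_Q$ be the center of $Q$. An arc counted by $K_Q$ starts in $B_{\rho/5}(x_Q)$ and leaves $B_{3\rho/10}(x_Q)$. Hence $Y_Q(0)\le K(x_Q;\rho/5,3\rho/10)$, and (P1) gives the first bound. It also gives the second one if $\rho\ge\eta$. If $\rho<\eta$ and $Y_Q(\eta)>0$, then $K(x_Q;\rho/5,\eta/4)\ge1$, and we conclude by (P1) and the Cauchy--Schwarz inequality.
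\end{proof}

\begin{proof}[Proof of Proposition \ref{prop energy}]
\textit{Step 1: Mass transport.}
Let $a(\gamma,z),b(\gamma,z)\ge0$, $z\in\Z^2$, be invariant under simultaneous integer translations of $\gamma$ and $z$. Suppose that $\sum_za(\gamma,z)\le\sum_zb(\gamma,z)<\infty$ for every $\gamma$. Then
\begin{equation}\label{transport}
\E\sum_{\gamma\in\Loops^\delta}a(\gamma,0)\le\E\sum_{\gamma\in\Loops^\delta}b(\gamma,0).
\end{equation}
This is the usual mass transport principle. Indeed, with $0/0:=0$, the quantity
\[
m(z,z'):=\E\sum_\gamma\frac{a(\gamma,z)\,b(\gamma,z')}{\sum_wb(\gamma,w)}
\]
depends only on $z-z'$. Hence $\sum_{z'}m(0,z')=\sum_zm(z,0)$, which implies \eqref{transport}.

\textit{Step 2: Large curves carry little energy.}
Let $R\ge1$. Write $\Hone(\Gamma_1^\delta\cap[0,1)^2)=X_R+X_R'$, where $X_R'$ comes from the curves with initial diameter at least $R$. For these curves set
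\[
a(\gamma,z)=\Hone\big(\gamma_1\cap(z+[0,1)^2)\big),\qquad
b(\gamma,z)=C\sum_{\rho\text{ dyadic}}\rho^3\sum_{Q\in\Q_\rho,\ Q\subset z+[0,1)^2}K_Q(\gamma),
\]
and set $a=b=0$ for the others. By \eqref{length estimate} and \eqref{N by K}, Step 1 applies for a suitable universal $C$. With Lemma \ref{lem counts} it gives
\[
\E X_R'\lesssim\sum_\rho\rho^3\rho^{-2}(\rho/R)^\alpha\lesssim R^{-\alpha}.
\]

\textit{Step 3: Conclusion.}
The curves that contribute to $X_R$ initially lie in $B_{R+3}$. By \eqref{length estimate}, \eqref{N by K} and Lemma \ref{lem counts},
\[
(\E X_R^2)^{1/2}\lesssim\sum_\rho\rho^3(R/\rho)^2\lesssim R^2.
\]
Together with Step 2 this proves the upper bound and the uniform integrability. Finally, a curve in $B_{50}$ that surrounds $B_2$ still lies in $B_{50}$ at time $1$, and then encloses an area of at least $2\pi$. So the lower bound follows from (P1), the isoperimetric inequality and translation invariance.
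\end{proof}

\section{Convergence}\label{sec conv}

\subsection{Idea of the proof}

Let a sequence of interfaces converge uniformly to a loop of $\Loops$. By Lemma \ref{lem compact} their flows have smooth limits, and we must show that the loop determines the limit. For a Jordan curve of measure zero, one traps the sequence between an inner and an outer smooth curve with a small area between them. A self-touching loop leaves no room for such curves. Nor is it enough that the enclosed domains are close in $L^1$. Two curves that are connected differently at a narrow neck enclose almost the same set, but their flows separate.

We therefore use a distance that sees the connectivity. An \emph{isotopy} is a smooth map $H\colon S^1\times[0,1]\to\R^2$ such that each $H(\cdot,\tau)$ is an embedding. Its \emph{cost} is the area it sweeps, counted with multiplicity. For smooth Jordan curves, regarded as unoriented, we set
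\[
\sw(\gamma,\tilde\gamma):=\inf\Big\{\int_0^1\!\!\int_{S^1}|\det DH|\ :\ H\text{ is an isotopy from }\gamma\text{ to }\tilde\gamma\Big\}.
\]
This satisfies the triangle inequality. Every point enclosed by exactly one of the two curves is swept, so
\begin{equation}\label{d dominates}
|D_\gamma(0)\,\triangle\,D_{\tilde\gamma}(0)|\le\sw(\gamma,\tilde\gamma).
\end{equation}
Thus $\sw$ is a nondegenerate $L^1$ version of the $L^2$ distance behind the gradient flow structure, which vanishes identically \cite{MM}. The analogous quantity for homotopies is known as homotopy area \cite{CW}.

The flow does not increase $\sw$. To estimate $\sw$, we puncture the plane along a lattice of mesh $\rho$ and pull the curve tight in its isotopy class. Passing from mesh $\rho/2$ to mesh $\rho$ costs about $\rho^2N_\rho$, much as in the deformation theorem of Federer and Fleming \cite{FF}, but now without losing embeddedness. These costs are summable because $p<2$. At a fixed mesh, uniformly close curves belong to the same isotopy class.

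\subsection{Convergence of a single interface}

The first lemma is an infinitesimal version of the fact that the area between nested curves is conserved.

\begin{lem}\label{lem contraction}
For smooth Jordan curves, $|D_\gamma(t)\,\triangle\,D_{\tilde\gamma}(t)|\le3\,\sw(\gamma,\tilde\gamma)$ for all $t\ge0$.
\end{lem}

\begin{proof}
Take an isotopy of cost $a$. By \eqref{d dominates}, the areas enclosed by its curves differ from $A:=|D_\gamma(0)|$ by at most $a$. If $2\pi t\ge A-a$, then $|D_\gamma(t)|\le a$ and $|D_{\tilde\gamma}(t)|\le2a$, so the symmetric difference has area at most $3a$.

For $2\pi t<A-a$, the flows of all curves of the isotopy exist and depend smoothly on $\tau$. They form an isotopy from $\gamma_t$ to $\tilde\gamma_t$. Its cost is $\int_0^1\int|w|\,ds\,d\tau$, where $w$ is the normal component of the derivative in $\tau$. If the curves move in the normal direction, linearizing the flow gives
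\[
\partial_tw=w_{ss}+k^2w,\qquad\partial_t(ds)=-k^2\,ds .
\]
By Kato's inequality, $\frac{d}{dt}\int|w|\,ds\le0$. So the cost stays at most $a$, and \eqref{d dominates} applies at time $t$.
\end{proof}

We will use the following theorem of Baer and Epstein: smooth Jordan curves that are freely homotopic in a planar domain are isotopic in that domain \cite[Theorem 2.1]{Epstein}, \cite[Section 1.2]{FaMa}. For contractible curves this holds because they bound discs in the domain. Such an isotopy may be very expensive. The next lemma removes its cost by squeezing the punctured plane.

\begin{lem}\label{lem squeeze}
Let $Z=z+\rho\Z^2$, and let $\gamma,\tilde\gamma$ be smooth Jordan curves that are freely homotopic in $\R^2\setminus Z$. Then
\[
\sw(\gamma,\tilde\gamma)\lesssim\rho^2\int_\gamma\frac{ds}{\dist(\cdot,Z)}+\rho^2\int_{\tilde\gamma}\frac{ds}{\dist(\cdot,Z)}.
\]
\end{lem}

\begin{proof}
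Let $G$ be a $\rho\Z^2$-periodic solution of $\Delta G=\rho^2\sum_{\zeta\in Z}\delta_\zeta-1$, where $\delta_\zeta$ is the Dirac mass, and let $X=\nabla G$. On $\R^2\setminus Z$ this field is smooth, with $\nabla\cdot X=-1$ and $|X|\lesssim\rho^2/\dist(\cdot,Z)$. Near each point of $Z$ it points away from that point. Hence its flow $\Phi_\tau$ exists for all $\tau\ge0$ and embeds $\R^2\setminus Z$ into itself, with $\det D\Phi_\tau=e^{-\tau}$.

Since $X\circ\Phi_\tau=D\Phi_\tau X$, the isotopy $\tau\mapsto\Phi_\tau\circ\gamma$, $0\le\tau\le T$, costs at most $\int_0^Te^{-\tau}d\tau\int_\gamma|X|\,ds$. The same holds for $\tilde\gamma$. If $H$ is an isotopy from $\gamma$ to $\tilde\gamma$ in $\R^2\setminus Z$, of cost $a$, then $\Phi_T\circ H$ has cost $e^{-T}a$. Therefore
\[
\sw(\gamma,\tilde\gamma)\le\int_\gamma|X|\,ds+e^{-T}a+\int_{\tilde\gamma}|X|\,ds,
\]
and we let $T\to\infty$.
\end{proof}

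We now choose a short representative of each class, using the standard normal form of curves on a punctured surface.

\begin{lem}\label{lem tight}
Let $\gamma$ be a smooth Jordan curve disjoint from $Z=z+\rho\Z^2$. There is a smooth Jordan curve $T_\rho\gamma$, freely homotopic to $\gamma$ in $\R^2\setminus Z$, with
\[
\dist(T_\rho\gamma,Z)\ge\rho/5,\qquad\ell(T_\rho\gamma)\lesssim\rho\big(1+N_{\rho/2}(\gamma)\big).
\]
\end{lem}

\begin{proof}
\textit{Step 1: Normal form.}
The edges joining neighboring points of $Z$ cut the plane into squares. Perturb $\gamma$ slightly so that it crosses them transversally. Suppose that an arc inside a square has both endpoints on the same edge. An innermost such arc bounds, together with that edge, a half-disc that contains no other part of the curve. Push the arc across the edge. This keeps the curve embedded, removes two crossings, and leaves the others in place.

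Repeat this as long as possible. If no crossing remains, let $T_\rho\gamma$ be a small circle at the center of a square. Otherwise we obtain a Jordan curve with crossings $p_1,\dots,p_n$ on edges $e_1,\dots,e_n$, indexed cyclically, such that $e_i\ne e_{i+1}$. The points $p_i$ lie in the same cyclic order on the perturbed original curve.

\textit{Step 2: We have $n\le5N_{\rho/2}(\gamma)+4$.}
Let $n\ge5$. Suppose that five consecutive edges $e_1,\dots,e_5$ have a common endpoint $\zeta$. Then the curve goes once around $\zeta$, so $e_5=e_1$, while $p_5\ne p_1$. After reversing the orientation if necessary, $p_5$ is closer to $\zeta$ than $p_1$. The arc starting at $p_5$ enters the corner of a square cut off by the arc from $p_1$ to $p_2$. It cannot return to $e_1$, so it leaves through $e_2$, between $\zeta$ and $p_2$. Inductively, $p_{i+4}$ lies on $e_i$ strictly closer to $\zeta$ than $p_i$ for every $i\geq1$. This is impossible for a closed curve.

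Edges of the square lattice that meet pairwise have a common endpoint. Hence among any five consecutive edges, two are at distance at least $\rho$. So the perturbed curve contains $\lfloor n/5\rfloor$ non-overlapping arcs of diameter at least $\rho$, which proves the claim.

\textit{Step 3: Straightening.}
Move the crossings into the middle thirds of their edges, preserving their order on each edge. Replace the arcs between them by straight segments. The segments in one square are disjoint, because their endpoints do not interlace. The polygon so obtained is simple and crosses the same sequence of edges, so it lies in the same homotopy class. It has length at most $\sqrt2\rho n$ and distance at least $\rho/(3\sqrt2)$ from $Z$. We round its corners to obtain $T_\rho\gamma$.
\end{proof}

We can now solve the flow from rough initial curves. Let $\overline\J_M$ be the closure of $\J_M$ in the uniform distance.

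\begin{prop}\label{prop rough}
The map $\gamma\mapsto(\one_{D_\gamma(t)})_{t\ge0}$ extends continuously from $\J_M$ to $\overline\J_M$, with values in $C([0,\infty);L^1(\R^2))$ with the supremum norm. Let $\gamma\in\overline\J_M$, and let $\gamma^n\in\J_M$ converge to $\gamma$.
\begin{enumerate}[(i)]
\item The image of $\gamma$ is a null set, and $D_\gamma(0)$ is the set of points around which $\gamma$ has nonzero winding number. With $A:=|D_\gamma(0)|$ we have $|D_\gamma(t)|=(A-2\pi t)_+$.
\item For $0<t<A/2\pi$, the domains $D_\gamma(t)$ are bounded by smooth Jordan curves $\gamma_t$ moving by curvature, and $\gamma^n_t\to\gamma_t$ smoothly with multiplicity one.
\item For $t>0$ with $t\ge A/2\pi$, we have $\ell(\gamma^n_t)\to0$.
\end{enumerate}
\end{prop}

\begin{proof}
\textit{Step 1: Choice of the punctures.}
Each $\gamma^n$ can be cut into at most $M\rho^{-p}+1$ arcs of diameter at most $\rho$. So $\gamma$ is covered by as many balls of radius $2\rho$, and its image is a null set. For dyadic $\rho$ put $Z_\rho=z+\rho\Z^2$, so that $Z_\rho\subset Z_{\rho/2}$. The average of $1/\dist(x,Z_\rho)$ over $z\in[0,1]^2$ is $\lesssim1/\rho$. Hence we can fix $z$ such that all $Z_\rho$ miss $\gamma$ and all $\gamma^n$, and
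\begin{equation}\label{generic z}
\sum_{\rho\text{ dyadic}}\rho^2\int_{\gamma^n}\frac{ds}{\dist(\cdot,Z_\rho)}<\infty\qquad\text{for every }n.
\end{equation}

\textit{Step 2: The sequence is Cauchy for $\sw$.}
The curves $T_\rho\gamma^n$ and $T_{\rho/2}\gamma^n$ are both homotopic to $\gamma^n$ in $\R^2\setminus Z_\rho$. They have distance at least $\rho/10$ from $Z_\rho$, and length $\lesssim M\rho^{1-p}$. By Lemma \ref{lem squeeze},
\[
\sw(T_\rho\gamma^n,T_{\rho/2}\gamma^n)\lesssim M\rho^{2-p}.
\]
By the same lemma and \eqref{generic z}, $\sw(\gamma^n,T_\rho\gamma^n)\to0$ as $\rho\downarrow0$ for fixed $n$. Summing the geometric series gives
\[
\sw(\gamma^n,T_\rho\gamma^n)\lesssim M\rho^{2-p}\qquad\text{for all $n$ and all dyadic $\rho$.}
\]
Now fix $\rho$. For large $n$, the uniform distance from $\gamma^n$ to $\gamma$ is smaller than $\dist(\gamma,Z_\rho)$. Then $\gamma^n$ is homotopic to $\gamma$ in $\R^2\setminus Z_\rho$ along straight lines. So for large $n,m$, Lemma \ref{lem squeeze} applies to $T_\rho\gamma^n$ and $T_\rho\gamma^m$, and we obtain
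\[
\limsup_{n,m\to\infty}\sw(\gamma^n,\gamma^m)\lesssim M\rho^{2-p}.
\]
Finally let $\rho\downarrow0$.

\textit{Step 3: Conclusion.}
By Lemma \ref{lem contraction}, $D_{\gamma^n}(t)$ converges in $L^1$, uniformly in $t$. Interlacing two sequences shows that the limit depends only on $\gamma$, and this gives the continuous extension. Winding numbers converge at every point off $\gamma$, so (i) follows from \eqref{area length}. By Lemma \ref{lem compact}, every subsequence of the flows has a smoothly convergent subsequence. Its limit bounds $D_\gamma(t)$, which proves (ii). Part (iii) is trivial if $A=0$. Otherwise, for $t'<A/2\pi$ we have $\ell(\gamma^n_t)\le\ell(\gamma^n_{t'})\to\ell(\gamma_{t'})$, and this tends to zero as $t'\uparrow A/2\pi$.
\end{proof}

The extensions for different $M$ agree. They define a Borel map on $\bigcup_M\overline\J_M$ that commutes with Euclidean motions. We keep the notation $s_\gamma$ for these curves.

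\subsection{Convergence of the partition}

\begin{proof}[Proof of Theorem \ref{thm limit}]
\textit{Step 1: A coupling.}
For $k\in\mathbb N$ and dyadic $\rho$, consider the following random variables.
\begin{itemize}
\item $R_k$ is the least radius of a ball about the origin that contains all curves of $\Loops^\delta$ meeting $B_k$.
\item $\Xi_k:=\sum_\rho\rho^p\sum_QY_Q(1/k)$, where $Q$ runs through the squares of $\Q_\rho$ that meet $B_k$.
\item $F_{k,\rho}$ is the number of these squares for which $B_\rho(x_Q)$ meets two distinct curves of diameter at least $1/k$.
\end{itemize}
By (P1), $R_k$ is tight as $\delta\downarrow0$. By Lemma \ref{lem counts}, $\E\,\Xi_k\le C_k\sum_\rho\rho^{p-2+\alpha}<\infty$. Each of the two curves in the definition of $F_{k,\rho}$ crosses the annulus with radii $\rho$ and $1/4k$ twice if $\rho<1/4k$. So (P2) gives $\limsup_{\delta\downarrow0}\E F_{k,\rho}\le C_k\rho^{-7/8}$.

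Take any sequence $\delta_n\downarrow0$. After passing to a subsequence, (P3) and Skorokhod's theorem give a probability space on which $\Loops^{\delta_n}\to\Loops$ almost surely, and on which all the variables above converge almost surely to finite limits. By Fatou's lemma, the limits $F^\infty_{k,\rho}$ satisfy $\E\sum_\rho\rho F^\infty_{k,\rho}<\infty$. Hence almost surely
\begin{equation}\label{four arms}
\rho F^\infty_{k,\rho}\to0\quad\text{as }\rho\downarrow0,\quad\text{for every }k.
\end{equation}
We fix a realization with all these properties.

\textit{Step 2: Matching the curves.}
Consider the curves of $\Loops^{\delta_n}$ that meet $B_k$ and have diameter at least $1/k$. They lie in a ball $B_{k'}$ with $k'\ge k$ independent of $n$. By \eqref{N by K} and the bound on $\Xi_{k'}$, they lie in a fixed class $\J_M$, and their number is bounded. Consequently every nonconstant loop of $\Loops$ is bounded and lies in some $\overline\J_M$. Moreover, only finitely many loops of $\Loops$ meet $B_k$ and have diameter larger than $1/k$.

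Suppose that, along a subsequence, curves $\gamma^n\ne\tilde\gamma^n$ of $\Loops^{\delta_n}$ converge to nonconstant loops $\gamma$ and $\tilde\gamma$. For large $k$, the set $\gamma\cap\tilde\gamma$ is covered by $F^\infty_{k,\rho}$ squares of side $\rho/4$. By \eqref{four arms},
\begin{equation}\label{small contact}
\Hone(\gamma\cap\tilde\gamma)=0.
\end{equation}
In particular $\gamma\ne\tilde\gamma$. So each nonconstant $\gamma\in\Loops$ is the limit of curves $\gamma^n\in\Loops^{\delta_n}$ that are unique for large $n$. Conversely, fix $k$. For large $n$, the Hausdorff convergence shows that every curve of $\Loops^{\delta_n}$ that meets $B_k$ and has diameter at least $1/k$ is such a $\gamma^n$. Here $\gamma$ belongs to the finite set $\mathcal S_k$ of loops of $\Loops$ that meet $B_{2k}$ and have diameter larger than $1/2k$.

\textit{Step 3: Convergence of the fields.}
Fix a cylinder $B_R\times[t_1,t_2]$ with $t_1>0$. A curve whose sign $s_\gamma$ is not constant on the cylinder must meet $B_{R+\sqrt{2t_2}+1}$ and enclose an area larger than $2\pi t_1$. By \eqref{def chi} and Step 2, for large $k$ and then large $n$ we have on the cylinder
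\[
\chi^{\delta_n}=\pm\prod_{\gamma\in\mathcal S_k}s_{\gamma^n},
\]
with a sign independent of $(x,t)$. By Proposition \ref{prop rough}, the product converges to $\prod_{\gamma\in\mathcal S_k}s_\gamma$ in $L^1(B_R)$, uniformly in $t$. The limits on different cylinders agree up to sign. They define a field on $\R^2\times(0,\infty)$ up to a global sign, and this field is a measurable function of $\Loops$. We choose the sign by an independent fair coin and call the result $\chi_*$.

We have shown that $\chi^{\delta_n}\to\chi_*$ almost surely up to sign. Since all the laws are invariant under a change of sign, this implies convergence in law. The law of $\chi_*$ does not depend on the sequence $\delta_n$, so the whole family converges. Scale invariance now follows from \eqref{scaling}, and Euclidean invariance from that of $\Loops$. This proves (i).

\textit{Step 4: The limiting curves are disjoint.}
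Suppose that $\gamma_t$ and $\tilde\gamma_t$ meet, for distinct $\gamma,\tilde\gamma\in\Loops$ and some $t>0$. They are smooth limits of disjoint flows, so $\gamma_t=\tilde\gamma_t$ by the strong maximum principle. For large $n$ the domains $D_{\gamma^n}(t)$ and $D_{\tilde\gamma^n}(t)$ then intersect, so the initial domains are nested. Their areas have the same limit $|D_\gamma(t)|+2\pi t$. Hence $D_\gamma(0)=D_{\tilde\gamma}(0)$ up to a null set.

The function $\one_{D_\gamma(0)}$ is locally constant off $\gamma$, and $\one_{D_{\tilde\gamma}(0)}$ is locally constant off $\tilde\gamma$. The two agree off $\gamma\cup\tilde\gamma$, so they combine to a locally constant function on $\R^2\setminus(\gamma\cap\tilde\gamma)$. By \eqref{small contact} this set is connected. The function therefore vanishes, which contradicts $|D_\gamma(0)|>0$.

Thus $\chi_*$ changes sign across each $\gamma_t$. Together with the finiteness of $\mathcal S_k$, this proves (ii). Part (iii) follows from parts (ii) and (iii) of Proposition \ref{prop rough}, applied to the loops of $\mathcal S_k$.
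\end{proof}

\begin{proof}[Proof of Theorem \ref{thm law}]
\textit{Step 1: The energy.}
By translation invariance, $e^\delta(1)=\E\int_{\Gamma_1^\delta}\varphi\,ds$ for any $\varphi\in C_c((0,1)^2)$ with integral one. Theorem \ref{thm limit}(iii) and Proposition \ref{prop energy} give $e^\delta(1)\to c_*\in(0,\infty)$ as $\delta\downarrow0$. By \eqref{scaling}, $\sqrt t\,e^\delta(t)=e^{\delta/\sqrt t}(1)$. This proves (i).

\textit{Step 2: Correlations.}
By translation invariance,
\[
\E\prod_i\chi^\delta(x_i,t_i)=\E\int_{[0,1]^2}\prod_i\chi^\delta(x_i+y,t_i)\,dy .
\]
The integral is a bounded continuous functional on fields with values $\pm1$. So (ii) follows from Theorem \ref{thm limit} and \eqref{scaling}.

For (iii) we must show that $f^\delta(x):=\E[\chi^\delta(0,1)\chi^\delta(x,1)]$ converges uniformly to $f(|x|)$ as $\delta\downarrow0$. Since $|f^\delta(x)-f^\delta(x')|\le2e^\delta(1)|x-x'|$, the convergence is locally uniform. Now let $|x|\ge100$ and $\delta\le1$. For $y\in\{0,x\}$, let $G_y$ be the event that all curves meeting $B_2(y)$ lie in $B_{|x|/3}(y)$. By (P1) its complement has probability $\lesssim|x|^{-\alpha}$. By \eqref{def chi}, the variable $\chi^\delta(y,1)\one_{G_y}$ depends only on the hexagons within distance $|x|/3+2$ of $y$, and it is odd under a change of all signs. Given the position of the tiling, the two variables are therefore independent with mean zero. Hence $|f^\delta(x)|\lesssim|x|^{-\alpha}$. This proves (iii) and the decay of $f$.

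\textit{Step 3: Porod's law.}
For a unit vector $\omega$ and $\varphi$ as in Step 1,
\[
\frac{1-f(r)}r=\E\int\varphi(y)\,\frac{|\chi_*(y+r\omega,1)-\chi_*(y,1)|}{r}\,dy .
\]
As $r\downarrow0$, the integral tends to $2\int_{\Gamma_1^*}\varphi\,|\nu\cdot\omega|\,ds$, where $\nu$ is the normal. It is bounded by a multiple of $\Hone(\Gamma^*_1\cap B_3)$, which is integrable. We pass to the limit and average over $\omega$. The mean of $|\nu\cdot\omega|$ is $2/\pi$, so the limit is $4c_*/\pi$.
\end{proof}

\section{Diffuse interfaces}\label{sec diffuse}

By scaling we may take $\eps=1$, and we write $u=u_1^\delta$. We trap $u$ between two curve shortening flows, using barriers of the type introduced by Evans, Soner and Souganidis \cite{ESS}; for profiles of finite width compare \cite{CE}. The point is that the barriers fit into the tubular neighborhoods of the initial curves. They therefore have the same connectivity as the original partition, and the area between them is controlled for all times.

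\subsection{Barriers}

\begin{lem}\label{lem profile}
There are $\kappa,c>0$ such that the following holds for $\delta\ge\kappa$. Put $T=\infty$ and $\theta=0$ for sharp wells, and $T=e^{c\delta}$ and $\theta=1/T$ for nondegenerate wells. Then $W'(-1+\theta)\ge0$, and there are $\Lambda\le\delta/4-1$, a number $v\ge0$ with $vt\le\frac12$ for $t\le T$, and a continuous nondecreasing function $g$ such that
\begin{itemize}
\item $g=-1+\theta$ on $(-\infty,0]$ and $g=1$ on $[\Lambda,\infty)$;
\item $g\in C^1((-\infty,\Lambda))\cap C^2([0,\Lambda))$, and $g''\le W'(g)+vg'$ on $[0,\Lambda)$.
\end{itemize}
\end{lem}

\begin{proof}
For sharp wells take $v=0$, $\Lambda=\int_{-1}^1(2W)^{-1/2}$, and the strictly increasing solution of $g'=\sqrt{2W(g)}$ on $[0,\Lambda]$ with $g(0)=-1$.

For nondegenerate wells put $a=-1+\theta$. Let $\psi$ be smooth and nondecreasing, with $\psi=0$ on $[-1,-\frac12]$ and $\psi=1$ on $[\frac12,1]$, and set
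\[
\tilde W:=W-W(a)+2W(a)\psi .
\]
For small $\theta$, the value $W(a)$ is comparable to $\theta^2$. Up to a constant depending on $W$, the function $\tilde W(s)$ is bounded below by $(s+1)^2-\theta^2$ on $[a,0]$, and by $(1-s)^2+\theta^2$ on $[0,1]$. Hence $\Lambda:=\int_a^1(2\tilde W)^{-1/2}\le C|\log\theta|=Cc\delta$. Let $g$ be the strictly increasing solution of $g'=\sqrt{2\tilde W(g)}$ on $[0,\Lambda]$ with $g(0)=a$. Then $g'(0)=0$ and
\[
g''=W'(g)+2W(a)\psi'(g)\le W'(g)+C\theta^2g',
\]
because $g'$ is bounded below where $|g|\le\frac12$. Take $v=C\theta^2$. The claims follow by choosing first $c$ small and then $\kappa$ large.
\end{proof}

Each $\gamma\in\Loops^\delta$ has two parallel curves at distance $\delta/2$. Let $\gamma^+$ be the one in the negative phase and $\gamma^-$ the one in the positive phase. Let $\chi_0^\pm$ be obtained from $\chi_0^\delta$ by moving each $\gamma$ to $\gamma^\pm$, and let $\chi^\pm$ be its evolution as in \eqref{def chi}.

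\begin{lem}\label{lem barrier}
For $0<t\le T$ we have $u\le-1+\theta$ on $\{\chi^+=-1\}$ and $u\ge1-\theta$ on $\{\chi^-=1\}$.
\end{lem}

\begin{proof}
By symmetry it suffices to prove the first claim. Let $S_t$ be the time slices of the closure of $\{\chi^+=-1\}$ in space-time. Set
\[
\bar u(x,t):=g\big(\dist(x,S_t)-1+vt\big).
\]
This function is lower semicontinuous, and it equals $-1+\theta$ on $S_t$. Any point at which $u(\cdot,0)=1$ has distance at least $\delta/4\ge\Lambda+1$ from $S_0$, so $u(\cdot,0)\le\bar u(\cdot,0)$. By the comparison principle, it remains to check that $\bar u$ is a viscosity supersolution.

Let a smooth function $\varphi$ touch $\bar u$ from below at $(x_0,t_0)$, for $t\le t_0$, and put $s_0=\dist(x_0,S_{t_0})-1+vt_0$. We have to show that
\begin{equation}\label{supersolution}
\partial_t\varphi-\Delta\varphi+W'(\varphi)\ge0\qquad\text{at }(x_0,t_0).
\end{equation}
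If $s_0\ge\Lambda$, then $\varphi$ has a local maximum with value $1$, and \eqref{supersolution} follows. If $s_0<0$, then $\bar u=-1+\theta$ near $(x_0,t_0)$ for $t\le t_0$, because every point of $S_{t_0}$ is a limit of points of $S_t$ as $t\uparrow t_0$. Again \eqref{supersolution} follows, since $W'(-1+\theta)\ge0$.

Let $0\le s_0<\Lambda$. Choose a point $y_0\in S_{t_0}$ nearest to $x_0$, and put $z_0=x_0-y_0\ne0$. As $g$ is nondecreasing,
\begin{equation}\label{doubling}
\varphi(y+z,t)\le g(|z|-1+vt)\qquad\text{for }y\in S_t,
\end{equation}
whenever $(y,z,t)$ is near $(y_0,z_0,t_0)$ and $t\le t_0$, with equality at that point. There are two cases.

\textit{Case 1: The point $y_0$ lies on a smooth curve $\gamma^+_{t_0}$.}
Then $\nu=z_0/|z_0|$ is normal to the curve; let $\tau$ be the tangent. Varying $z$ in the direction $\nu$ gives $\partial_\nu^2\varphi\le g''(s_0)$. Now fix $z=z_0$ and let $y$ vary on the moving curve. The intrinsic heat operator of the curve acts on ambient functions as $\partial_t-\partial_\tau^2$. So \eqref{doubling} gives $\partial_t\varphi-\partial_\tau^2\varphi\ge vg'(s_0)$. Together these yield $\partial_t\varphi-\Delta\varphi\ge vg'(s_0)-g''(s_0)\ge-W'(g(s_0))$.

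\textit{Case 2: A component of the negative phase shrinks to $y_0$ at time $t_0$.}
Since it becomes round, $S_t$ contains $B_{\sqrt{t_0-t}}(y_0)$ for $t<t_0$ close to $t_0$. Hence $\varphi(x_0,t)\le g(s_0-\sqrt{t_0-t})$. This forces $g'(s_0)=0$ and $\partial_t\varphi\ge0$. Taking $y=y_0$ and $t=t_0$ in \eqref{doubling} then gives $\Delta\varphi\le g''(s_0)\le W'(g(s_0))$. This proves \eqref{supersolution}.
\end{proof}

\subsection{The scaling limit}

\begin{proof}[Proof of Theorem \ref{thm AC}]
\textit{Step 1: Argument for \eqref{AC estimate}.}
Let $A_\gamma(t):=D_{\gamma^+}(t)\,\triangle\,D_{\gamma^-}(t)$. The domain $D_\gamma(t)$ stays nested between $D_{\gamma^+}(t)$ and $D_{\gamma^-}(t)$. So off $\bigcup_\gamma A_\gamma(t)$ we have $\chi^+=\chi^\delta=\chi^-$, and Lemma \ref{lem barrier} gives $|u-\chi^\delta|\le\theta$ there.

We may assume $t\ge25\delta^2$, since otherwise \eqref{AC estimate} is trivial. By \eqref{area length}, $|A_\gamma(t)|\le|A_\gamma(0)|$. If $\diam\gamma<\sqrt t$, then both parallel curves enclose an area less than $\pi t$, so $A_\gamma(t)$ is empty. We apply \eqref{transport} with
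\[
a(\gamma,z)=\big|A_\gamma(t)\cap(z+[0,1)^2)\big|,\qquad
b(\gamma,z)=\big|A_\gamma(0)\cap(z+[0,1)^2)\big|\,\one_{\{\diam\gamma\ge\sqrt t\}} .
\]
The sets $A_\gamma(0)$ are the disjoint tubular neighborhoods of radius $\delta/2$. By translation invariance and (P1),
\[
\Prob\Big(x\in\bigcup_\gamma A_\gamma(t)\Big)\le\Prob\big(K(0;\delta,\sqrt t/4)\ge1\big)\lesssim\Big(\frac\delta{\sqrt t}\Big)^\alpha .
\]
Since $\theta\le1/t$ for $t\le T$, this proves \eqref{AC estimate}.

\textit{Step 2: Argument for (i) and for the correlations.}
Enlarge $\kappa$ so that $c\kappa\ge3$. Then $\eps^2e^{c\delta/\eps}\ge1/\eps$ when $\delta\ge\kappa\eps|\log\eps|$. So in both cases \eqref{AC estimate} shows that $u_\eps^\delta-\chi^\delta\to0$ in $L^1_{\rm loc}$ in probability, and (i) follows from Theorem \ref{thm limit}. Since $|u|\le1$ and \eqref{AC estimate} is uniform in $x$, the statements on correlations follow from Theorem \ref{thm law}.

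\textit{Step 3: Argument for \eqref{AC lower}.}
Let $\phi(s)=\int_{-1}^s\sqrt{2W}$. By Young's inequality the energy density is at least $|\nabla(\phi\circ u)|$. The law of $u$ is translation invariant, so for $r>0$ and any unit vector $\omega$,
\[
\E\big|\phi(u(r\sqrt t\,\omega,t))-\phi(u(0,t))\big|\le r\sqrt t\;\E\big|\omega\cdot\nabla(\phi\circ u)(0,t)\big| .
\]
By \eqref{AC estimate} and Theorem \ref{thm law}(iii), the left-hand side tends to $\frac\sigma2(1-f(r))$ as $t\to\infty$, uniformly in $\omega$. Averaging over $\omega$ gives
\[
\liminf_{t\to\infty}\sqrt t\;\E|\nabla(\phi\circ u)(0,t)|\ge\frac{\pi\sigma}4\,\frac{1-f(r)}r .
\]
By Porod's law, the right-hand side tends to $\sigma c_*$ as $r\downarrow0$.
\end{proof}

\end{document}
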